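\documentclass{amsart}
\usepackage{amsmath,amssymb,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\pA}{\mathsf{A}}
\newcommand{\pB}{\mathsf{B}}
\newcommand{\pC}{\mathsf{C}}
\newcommand{\ep}{\varepsilon}

\begin{document}

\title[Optimal Sobolev growth for the cubic resonant system]{On the optimal growth of Sobolev norms for the 2D cubic resonant system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the optimal exponent for the growth of Sobolev norms in the cubic resonant system on $\Z^2$. Every smooth solution has $h^s$ norm $O((t\sqrt{\log t})^{s-1})$, and we construct a small smooth solution whose $h^s$ norm is $t^{s-1+o(1)}$ as $t\to\infty$, for all $s>1$ at once. It follows that the optimal rate for the cubic NLS on $\R\times\T^2$, in the modified scattering regime, is $(\log t)^{s-1+o(1)}$. The lower bound of Hani, Pausader, Tzvetkov and Visciglia for this problem was $\exp(c\sqrt{\log\log t})$, along a sequence of times. Our upper bound shows that the fastest interactions are rectangles with exactly one low frequency vertex, and the growing solution is assembled from such rectangles.
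\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Main results}
We consider the cubic resonant system
\begin{equation}\label{RS}
i\partial_t u_j=\sum_{\mathcal R(j)}u_{j_1}\bar u_{j_2}u_{j_3},\qquad j\in\Z^2,
\end{equation}
for complex functions $u_j(t)$, where
\[
\mathcal R(j)=\{(j_1,j_2,j_3)\in(\Z^2)^3:\ j_1-j_2+j_3=j,\ |j_1|^2-|j_2|^2+|j_3|^2=|j|^2\}.
\]
Write $\|u\|_{h^s}^2=\sum_j\langle j\rangle^{2s}|u_j|^2$, and call a sequence \emph{smooth} if it belongs to every $h^s$. The $h^0$ and $h^1$ norms are conserved. Our first theorem says how fast the higher norms can grow.

\begin{theorem}\label{thm1}
\begin{enumerate}
\item Let $s\ge2$, $u(0)\in h^s$ and $E=\|u(0)\|_{h^1}^2$. The solution of \eqref{RS} is global, and for $t\ge0$
\begin{equation}\label{upper}
\|u(t)\|_{h^s}\lesssim_s\|u(0)\|_{h^s}+E^{1/2}\Big(Et\sqrt{\log(e+Et)}\Big)^{s-1}.
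\end{equation}
Consequently, a smooth solution satisfies $\|u(t)\|_{h^s}=O((t\sqrt{\log t})^{s-1})$ as $t\to\infty$, for every $s>1$.
\item Let $\lambda(t)>0$ tend to infinity, however slowly. There is a smooth solution of \eqref{RS} such that, for every $s>1$ and all sufficiently large $t$,
\begin{equation}\label{lower}
\|u(t)\|_{h^s}\ge t^{s-1}(\log t)^{-\lambda(t)}.
\end{equation}
Its initial datum can be taken arbitrarily small in any prescribed Sobolev norm.
\end{enumerate}
\end{theorem}

The system \eqref{RS} governs the long time behavior of the equation
\begin{equation}\label{NLS}
(i\partial_t+\Delta)U=|U|^2U\qquad\text{on }\R\times\T^2.
\end{equation}
Fix an integer $K\ge30$. Hani, Pausader, Tzvetkov and Visciglia \cite{HPTV} proved that small, smooth, localized solutions of \eqref{NLS} are \emph{asymptotically resonant}: after removal of the free flow, they follow \eqref{RS} in $H^K$, in the time variable $\pi\log t$. Section \ref{sec:MS} contains the precise definition.

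\begin{theorem}\label{thm2}
\begin{enumerate}
\item Every asymptotically resonant solution of \eqref{NLS} satisfies
\[
\|U(t)\|_{H^s}=O\Big(\big(\log t\,\sqrt{\log\log t}\,\big)^{s-1}\Big)\quad\text{as }t\to\infty,\qquad 1<s\le K.
\]
\item Let $\lambda(t)>0$ tend to infinity. There are asymptotically resonant solutions, with arbitrarily small mass and energy, such that for $1<s\le K$ and all sufficiently large $t$,
\[
\|U(t)\|_{H^s}\ge(\log t)^{s-1}(\log\log t)^{-\lambda(t)}.
\]
\end{enumerate}
\end{theorem}

\begin{remark}
For the solution in Theorem \ref{thm1}(2), the quotient $\log\|u(t)\|_{h^s}/\log t$ converges to $s-1$. No passage to a sequence of times is needed.
\end{remark}

\begin{remark}
We do not determine the optimal rate for the full cubic NLS on $\T^2$. See Section \ref{sec:app}.
\end{remark}

\subsection{Background and motivations}
Three lines of work lead to this problem.

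\smallskip
\noindent\textbf{(1) Growth of Sobolev norms on the torus.}
Bourgain \cite{B} asked whether high Sobolev norms can be unbounded for the defocusing periodic NLS, and at what rate. Upper bounds of order $t^{s-1+\epsilon}$ are known for the cubic equation on $\T^2$; see \cite{PTV} and its references. Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT} used finite invariant sets of \eqref{RS} to obtain arbitrarily large finite growth. Guardia and Kaloshin \cite{GK} bounded the time by a power of the growth factor. X.~Chen \cite{Chen} has recently answered the existence question on $\T^2$: for each $s>1$ there are small $H^s$ data for which the $H^s$ norm tends to infinity. Precise rates have been found for some solvable resonant models; see \cite{BG} and its references.

\smallskip
\noindent\textbf{(2) Cascades on waveguides.}
Hani \cite{H} showed that \eqref{RS} has unbounded orbits. In \cite{HPTV} this was made quantitative and transferred to \eqref{NLS}. The resulting lower bounds, valid along a sequence of times, are $\exp(c\sqrt{\log t})$ for \eqref{RS} and $\exp(c\sqrt{\log\log t})$ for \eqref{NLS}. This is the closest earlier work. To our knowledge, the optimal exponent was not known for either equation.

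\smallskip
\noindent\textbf{(3) The structure of the resonant sum.}
Yang and Zhao \cite{YZ} study scattering for the version of \eqref{RS} with dispersion in an additional variable $x\in\R^2$. Two points of their argument are the basis of ours. They replace the unavailable trilinear $\ell^2$ estimate by estimates in which one factor is measured in a stronger norm. They also symmetrize weights over the four resonant frequencies, where the weight $\langle j\rangle^2$ cancels (the cancellation behind the $h^1$ conservation law used in \cite{HPTV}). We apply both devices to the weight $\langle j\rangle^{2s}$. This proves \eqref{upper}, and it indicates which interactions could attain that bound.

\subsection{Comparison with earlier cascades}
The four frequencies of a resonant interaction form a rectangle. When the $h^1$ norm is bounded, a mode of frequency $N$ has amplitude $O(N^{-1})$. A single rectangle with four such modes therefore needs a time of order at least $N^2$ to exchange its mass. Rectangles whose four amplitudes have the same scale are the building blocks in \cite{CKSTT,GK,H,HPTV}.

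If one vertex has low frequency and amplitude of order one, the exchange takes a time of order $N$ only. The basic example is the square
\[
0,\quad j,\quad (1+i)j,\quad ij,
\]
where $\Z^2$ is identified with $\Z[i]$. Carles and Faou \cite{CF} used these squares to generate high modes of small amplitude. Iterating them suggests that energy can reach frequency $N\approx t$ at time $t$, which is the rate in \eqref{lower}. There are three obstacles. The self-interaction of the low mode detunes the exchange. The iterated squares contain unwanted right angles, through which mass leaks to other modes. Finally, losing a fixed fraction of the energy at each step would change the exponent.

\subsection{Outline of the proof}
The construction deals with these obstacles as follows.

\smallskip
1. \emph{Separate low modes for each step.} We perturb the squares so that each step has its own low vertices, which we call catalysts. A generic perturbation produces no right angles other than those on an explicit list.

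\smallskip
2. \emph{Restoring the resonance.} The high modes of each generation are coupled linearly through further low modes, which we call mixers. One eigenvalue of this coupling compensates exactly for the self-interaction of the catalysts.

\smallskip
3. \emph{Timing the steps.} Each step uses many catalysts with slightly different amplitudes, hence slightly different time frequencies. Their sum is a Fej\'er kernel in time, so the step is active only in a prescribed window, where it is almost lossless. The resulting equations are a time dependent form of the dyadic model in \cite{KP}. The principle of passing energy through a quadratic system one timed step after another comes from Tao \cite{T}.

\smallskip
This gives a finite cascade with $n$ steps whose initial datum involves only frequencies of size $n^{O(1)}$. We then superpose noninteracting cascades, as in \cite{H,HPTV}.

\subsection{Organization of the paper}
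Section 2 fixes notation and states the results quoted from \cite{HPTV}. Section 3 proves the upper bound. Section 4 constructs the frequency set, and Section 5 analyzes the dynamics on it. Section 6 completes both proofs, and Section 7 contains some remarks.

\section{Preliminaries}

\subsection{Notations}
We write $X\lesssim Y$ for $X\le CY$ and set $\langle j\rangle=(1+|j|^2)^{1/2}$. The plane is identified with $\mathbb C$, and $P\cdot Q$ is the real inner product. A \emph{right triangle} consists of three distinct points with $(P_1-P_2)\cdot(P_3-P_2)=0$.

The right side of \eqref{RS} is dominated by a convolution. Hence \eqref{RS} is a locally well-posed ODE in $\ell^1$ and in $h^s$ for $s>1$.

We will use the Schwartz--Zippel lemma in the following form. Given $J$ nonzero real polynomials of degree at most two, and a set of more than $2J$ admissible values for each variable, there is an admissible choice at which none of the polynomials vanishes.

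\subsection{Closed sets}
The elements of $\mathcal R(j)$ are the triples $(j+p,j+p+q,j+q)$ with $p\cdot q=0$. Those with $p=0$ or $q=0$ contribute $2Mu_j-|u_j|^2u_j$, where $M=\|u\|_{\ell^2}^2$ is conserved. So $v=e^{2iMt}u$ solves
\begin{equation}\label{red}
i\partial_tv_j=-|v_j|^2v_j+2\sum v_{j_1}\bar v_{j_2}v_{j_3}.
\end{equation}
Here each nondegenerate rectangle with vertex $j$ is counted once, and $j_2$ is the vertex opposite to $j$. Equation \eqref{red} is invariant under translations of $\Z^2$ and under $v(t)\mapsto\alpha v(\alpha^2t)$ for $\alpha>0$.

As in \cite{CKSTT}, a set $\Lambda\subset\Z^2$ is \emph{closed} if it contains the fourth vertex of the rectangle determined by each of its right triangles. Sequences supported in a closed set form an invariant subspace for \eqref{red}.

\subsection{Modified scattering}\label{sec:MS}
Let $x$ be the real variable of $\R\times\T^2$, and let $\widehat F(\xi,j)$ be the Fourier transform of $F$ in all variables. Following \cite{HPTV}, put
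\[
\|F\|_S=\|F\|_{H^K}+\|xF\|_{L^2},\qquad
\|F\|_{S^+}=\|F\|_S+\|(1-\partial_x^2)^4F\|_S+\|xF\|_S.
\]
It is shown in \cite[Section 2]{HPTV} that
\begin{equation}\label{Z}
\sup_\xi\|\widehat F(\xi,\cdot)\|_{h^1}\lesssim\|F\|_S.
\end{equation}
For $G_0\in S$, define $G(\tau)$ by letting $\widehat G(\tau,\xi,\cdot)$ solve \eqref{RS} with datum $\widehat G_0(\xi,\cdot)$, for almost every $\xi$. We call a solution $U\in C((0,\infty);H^K)$ of \eqref{NLS} \emph{asymptotically resonant} if, for some $G_0\in S$,
\begin{equation}\label{asy}
\|U(t)-e^{it\Delta}G(\pi\log t)\|_{H^K}\to0\qquad\text{as }t\to\infty.
\end{equation}

\begin{theorem}[{\cite[Theorems 1.1 and 1.2]{HPTV}}]\label{thmHPTV}
There is $\epsilon_0=\epsilon_0(K)>0$ with the following properties. If $\|U(0)\|_{S^+}\le\epsilon_0$, then the solution of \eqref{NLS} exists for all $t>0$ and is asymptotically resonant. If $\|G_0\|_{S^+}\le\epsilon_0$, then some solution $U\in C((0,\infty);H^K)$ of \eqref{NLS} satisfies \eqref{asy}.
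\end{theorem}

This theorem is used only to pass from \eqref{RS} to \eqref{NLS}.

\section{Estimates for the resonant sum and the upper bound}

A trilinear $\ell^2$ estimate does hold when one vertex of the rectangle is fixed.

\begin{lemma}\label{vertex}
For $j_0\in\Z^2$ and nonnegative sequences $f,g,h$,
\[
\sum_{p\cdot q=0,\ p,q\ne0}f_{j_0+p}\,g_{j_0+p+q}\,h_{j_0+q}\le\|f\|_{\ell^2}\|g\|_{\ell^2}\|h\|_{\ell^2}.
\]
\end{lemma}

\begin{proof}
We may take $j_0=0$. Fix a line $L$ through the origin. The map $(p,q)\mapsto p+q$ is injective on $L\times L^\perp$. By the Cauchy--Schwarz inequality, the terms with $p\in L$ contribute at most
\[
\|f\|_{\ell^2(L\setminus\{0\})}\|h\|_{\ell^2(L^\perp\setminus\{0\})}\|g\|_{\ell^2}.
\]
The sets $L\setminus\{0\}$ are disjoint, so a second application of Cauchy--Schwarz sums these bounds over $L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}(1)]
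For a resonant quadruple $(j_0,j_1,j_2,j_3)$ put $e_r=\langle j_r\rangle^2$, so that $e_0+e_2=e_1+e_3$. Symmetrization gives
\[
\frac{d}{dt}\|u\|_{h^s}^2=\frac12\operatorname{Im}\sum_{j_0}\sum_{\mathcal R(j_0)}\Omega_s\,\bar u_{j_0}u_{j_1}\bar u_{j_2}u_{j_3},
\qquad\Omega_s=e_0^s+e_2^s-e_1^s-e_3^s.
\]
We have $\Omega_0=\Omega_1=0$, which gives the two conservation laws. For every $s$, the symbol $\Omega_s$ vanishes on degenerate rectangles.

Let $s\ge2$. After taking absolute values, the symmetries of the rectangle allow us to assume that $e_0$ is the smallest of the four numbers and that $e_1\le e_3$. Then $e_3\le e_2\le2e_3$, and
\[
0\le\Omega_s=s(s-1)\int_0^{e_1-e_0}\!\!\int_0^{e_3-e_0}(e_0+a+b)^{s-2}\,db\,da
\lesssim_s\langle j_1\rangle\langle j_2\rangle^s\langle j_3\rangle^{s-1}.
\]
Applying Lemma \ref{vertex} for each $j_0$, we find
\begin{equation}\label{energy}
\Big|\frac{d}{dt}\|u\|_{h^s}^2\Big|\lesssim_s\|u\|_{\ell^1}\|u\|_{h^1}\|u\|_{h^{s-1}}\|u\|_{h^s}.
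\end{equation}

Assume $E>0$ and set $Y=E^{-1/2}\|u\|_{h^s}\ge1$. Interpolation gives $\|u\|_{h^{s-1}}\le E^{1/2}Y^{\frac{s-2}{s-1}}$. Splitting the sum at $|j|=e+Y$ gives the Brezis--Gallou\"et inequality $\|u\|_{\ell^1}\lesssim E^{1/2}\sqrt{\log(e+Y)}$. Thus $Z=Y^{1/(s-1)}$ satisfies
\[
|Z'|\lesssim_sE\sqrt{\log(e+Z)}.
\]
So the solution is global, and $Z_*=\max_{[0,t]}Z$ obeys $Z_*\le Z(0)+C_sEt\sqrt{\log(e+Z_*)}$. Either $Z_*\le2Z(0)$, or $Z_*/\sqrt{\log(e+Z_*)}\lesssim_sEt$ and hence $Z_*\lesssim_sEt\sqrt{\log(e+Et)}$. This proves \eqref{upper}. For $1<s<2$, interpolate between $h^1$ and $h^2$.
\end{proof}

\section{Construction of the frequency set}

\subsection{The points and the rectangles}
Let $n$ be a large integer, and set
\[
D=n^{12},\qquad m=D^2,\qquad\omega_k=(1+i)^k,\qquad
\mu_k=\begin{cases}3m,&k\text{ even},\\3m+1,&k\text{ odd}.\end{cases}
\]
For $0\le k<n$ and $1\le l\le m$, take independent real indeterminates $p_{k,l},q_{k,l}$ and put
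\[
\sigma_{k,l}=\tfrac12(p_{k,l}+q_{k,l}),\qquad\delta_{k,l}=\tfrac12(p_{k,l}-q_{k,l}).
\]
When $k$ and $l$ are fixed, we write $p,q,\sigma,\delta$ for these four linear forms.

For $0\le k\le n$ we define a set $Y_k$ of $\mu_k$ linear forms. It contains all $p_{k,l},q_{k,l}$ if $k<n$, and all $\sigma_{k-1,l}$ if $k>0$. Its remaining elements are new indeterminates. Finally, take one more indeterminate $x_{k,\ep}$ for each $k$ and each unit $\ep\in\{\pm1,\pm i\}$. Our points are
\begin{align*}
\pA(k,l,\ep)&=\ep\,\omega_{k+1}\delta_{k,l}&&\text{(catalysts)},\\
\pB(k,y,\ep)&=\ep\,\omega_k(1+iy),\quad y\in Y_k&&\text{(carriers)},\\
\pC(k,y,\ep)&=\ep\,\omega_k(x_{k,\ep}+iy),\quad y\in Y_k&&\text{(mixers)}.
\end{align*}
They are distinct as polynomials. They form the following rectangles; in (R2) and (R3) the vertices are in cyclic order.
\begin{itemize}
\item[(R1)] The squares $\{\pA(k,l,\ep)\}_\ep$ and $\{\pB(k,y,\ep)\}_\ep$.
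\item[(R2)] The rectangles $\pB(k,y,\ep),\ \pB(k,y',\ep),\ \pC(k,y',\ep),\ \pC(k,y,\ep)$, for $y\ne y'$.
\item[(R3)] For each $(k,l)$, the eight squares
\begin{gather*}
\pB(k,p,\ep),\quad\pB(k+1,\sigma,\ep),\quad\pB(k,q,i\ep),\quad\pA(k,l,\ep);\\
\pB(k,q,\ep),\quad\pB(k+1,\sigma,\ep),\quad\pB(k,p,i\ep),\quad\pA(k,l,-\ep).
\end{gather*}
\end{itemize}
To check (R3), and for later use, consider the four points
\begin{equation}\label{V}
V_0=(1+i)\delta,\quad V_1=X_1+ip,\quad V_2=(1+i)(X_2+i\sigma),\quad V_3=i(X_3+iq).
\end{equation}
If $X_1=X_2=X_3$, then $V_3-V_0=i(V_1-V_0)$ and $V_0+V_2=V_1+V_3$, so they form a square. Taking all $X_r=1$ and multiplying by $\ep\omega_k$ gives the first family in (R3). Exchanging $p$ and $q$ gives the second.

\subsection{Exclusion of other right angles}

\begin{lemma}\label{classify}
Let $P_1,P_2,P_3$ be three distinct points from the above list. If $(P_1-P_2)\cdot(P_3-P_2)$ is the zero polynomial, then they are vertices of one of the rectangles \textup{(R1)--(R3)}.
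\end{lemma}

\begin{proof}
We give each point a \emph{label}, an \emph{offset} and a \emph{base}; the point is the sum of its offset and its base. For $\pB(k,y,\ep)$ and $\pC(k,y,\ep)$, the label is $y$, the offset is $i\ep\omega_ky$, and the bases are $\ep\omega_k$ and $\ep\omega_kx_{k,\ep}$ respectively. For $\pA(k,l,\ep)$, the label is $\delta_{k,l}$ and the base is $0$.

Two distinct labels are never proportional. Three distinct labels are linearly dependent only if they belong to a single quadruple $\{p,q,\sigma,\delta\}$, because different quadruples and the remaining labels involve disjoint sets of indeterminates.

Write the offset of $P_r$ as $o_r=\alpha_rL_r$, where $\alpha_r$ is an eighth root of unity and $L_r$ is a positive multiple of the label. Points with the same label have the same $L_r$. The part of our polynomial which is quadratic in the label variables must vanish. Thus $(o_1-o_2)\cdot(o_3-o_2)=0$, that is,
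\begin{equation}\label{quad}
L_2\big(L_2-(\alpha_1\cdot\alpha_2)L_1-(\alpha_2\cdot\alpha_3)L_3\big)=-(\alpha_1\cdot\alpha_3)L_1L_3.
\end{equation}

\smallskip
\noindent\textbf{Case 1: $o_2$ equals $o_1$ or $o_3$.} Say $o_1=o_2$. Then $\{P_1,P_2\}=\{\pB(k,y,\ep),\pC(k,y,\ep)\}$ for some $k,y,\ep$, and so $(P_3-P_2)\cdot\ep\omega_k=0$. Separating the label variables from the others, we see that $o_3\perp\ep\omega_k$, and that the bases of $P_2$ and $P_3$ have the same nonzero component along $\ep\omega_k$. A base is orthogonal to the corresponding offset, so both bases are parallel to $\ep\omega_k$. They are therefore equal, and the triangle lies in a rectangle (R2).

\smallskip
From now on $o_2\ne o_1$ and $o_2\ne o_3$.

\smallskip
\noindent\textbf{Case 2: $P_2$ shares its label with $P_1$ or $P_3$.} Say $L_1=L_2$. Then \eqref{quad} reads
\[
(1-\alpha_1\cdot\alpha_2)L_2=(\alpha_2\cdot\alpha_3-\alpha_1\cdot\alpha_3)L_3.
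\]
Since $\alpha_1\ne\alpha_2$, all three labels agree. After possibly exchanging $P_1$ and $P_3$, we have $o_2=io_1$ and $o_3=-o_1$. If the points are catalysts, they lie in a square (R1). Otherwise, up to a common factor $\ep\omega_k$, they are $X_1+iy$, $i(X_2+iy)$ and $-(X_3+iy)$. Here each $X_r$ is $1$ or an indeterminate, and the indeterminates that occur are distinct. The inner product is a positive multiple of
\[
X_2^2-X_1X_3+y(X_1-X_3).
\]
This vanishes identically only if $X_1=X_2=X_3=1$, which is again (R1).

\smallskip
\noindent\textbf{Case 3: the label of $P_2$ differs from both other labels.} Now $L_2$ does not divide $L_1L_3$. So \eqref{quad} forces
\[
\alpha_1\cdot\alpha_3=0,\qquad L_2=(\alpha_1\cdot\alpha_2)L_1+(\alpha_2\cdot\alpha_3)L_3.
\]
Both coefficients are nonzero, and the three labels are distinct members of one quadruple $\{p,q,\sigma,\delta\}$. The offsets with labels $p,q$ lie on the two lines $\R\omega_k$ and $i\R\omega_k$. Those with labels $\sigma,\delta$ lie on the two bisectors of these lines. Since $o_1\perp o_3$, the labels of $P_1,P_3$ are $\{p,q\}$ or $\{\sigma,\delta\}$.

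In either event there are eight orthogonal pairs of offsets with these labels, and by inspection each belongs to a diagonal of one of the eight squares (R3). The offsets of that square also form a square, by \eqref{V} with all $X_r=0$. The point $o_2\ne0$ lies on the circle with diameter $[o_1,o_3]$, which passes through the origin, and on one of the other two lines through the origin. This leaves at most two possibilities for $o_2$. They must be the offsets of the other two vertices of the square.

Hence, up to a factor $\ep\omega_k$ and an exchange of $p$ and $q$, our points are three consecutive points of \eqref{V}. As before, each $X_r$ is $1$ or an indeterminate, and the indeterminates are distinct. The inner products of the two sides meeting at $V_0,V_1,V_2,V_3$ are, respectively,
\[
\sigma(X_3-X_1),\quad(X_1-X_2)(X_1+q),\quad(\delta-X_2)(X_1+X_3-2X_2),\quad(X_3-X_2)(X_3-p).
\]
Each vanishes identically only if all the $X_r$ appearing in it equal $1$. So the triangle lies in a square (R3).
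\end{proof}

\begin{proposition}\label{set}
The indeterminates can be given real values so that the points are distinct and form a closed set $\Lambda_n\subset\Z^2$ whose rectangles are exactly \textup{(R1)--(R3)}. For an absolute constant $C$, we have $\#\Lambda_n\le n^C$, and all catalysts, all mixers and the carriers with $k=0$ have modulus at most $n^C$. Moreover $|\pB(k,y,\ep)|\ge2^{k/2}$.
\end{proposition}

\begin{proof}
There are $O(nm)$ points. Consider the squared distances between them, together with all those inner products $(P_1-P_2)\cdot(P_3-P_2)$ which are not identically zero. These are $O(n^3m^3)$ nonzero polynomials of degree at most two.

Let $x_{k,\ep}$ and the indeterminates belonging to $Y_k$ range over $2^{1-\lfloor k/2\rfloor}\{1,\dots,R\}$, where $R$ is a large multiple of $n^3m^3$. By the Schwartz--Zippel lemma, some choice makes all these polynomials nonzero. Since $2^{\lfloor k/2\rfloor}$ divides $\omega_k$ in $\Z[i]$, the product of $\omega_k$ with any such value lies in $2\Z[i]$ and has modulus $O(R)$. This gives integrality and the upper bounds. Lemma \ref{classify} gives the assertion about rectangles, and the last assertion follows from $|1+iy|\ge1$.
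\end{proof}

\section{Dynamics on the frequency set}

This section proves the following finite cascade.

\begin{proposition}\label{cascade}
There is an absolute constant $C_1$ with the following property. For every large $n$ there are $T_n\in[1,n^{C_1}]$ and a global solution $v^n$ of \eqref{red}, supported in $\Lambda_n$, such that $|v_j^n(0)|\le2$ for all $j$, $v^n_j(0)=0$ for $|j|>n^{C_1}$, and
\begin{equation}\label{front}
\Big(\sum_{|j|\ge t/(2T_n)}|v_j^n(t)|^2\Big)^{1/2}\ge n^{-C_1}\frac{T_n}{t}\qquad\text{for }T_n\le t\le2^{n/2}T_n.
\end{equation}
\end{proposition}

\subsection{The reduced equations and the initial data}
We look for a solution taking the values $a_{k,l}$, $b_{k,y}$, $c_{k,y}$ at $\pA(k,l,\ep)$, $\pB(k,y,\ep)$, $\pC(k,y,\ep)$, independently of $\ep$. Each point occurring in (R3) lies in exactly two of those squares. By Proposition \ref{set}, the ansatz is consistent and \eqref{red} becomes
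\begin{align}
i\dot a_{k,l}&=|a_{k,l}|^2a_{k,l}+4b_{k,p}b_{k,q}\bar b_{k+1,\sigma},\label{eqa}\\
i\dot b_{k,y}&=|b_{k,y}|^2b_{k,y}+2c_{k,y}\sum_{y'\ne y}\bar c_{k,y'}b_{k,y'}+Q_{k,y}(a,b),\label{eqb}\\
i\dot c_{k,y}&=-|c_{k,y}|^2c_{k,y}+2b_{k,y}\sum_{y'\ne y}c_{k,y'}\bar b_{k,y'}.\label{eqc}
\end{align}
The first terms of \eqref{eqa} and \eqref{eqb} have a plus sign because of the squares (R1). For each $(k,l)$,
\[
Q_{k,p}=4a_{k,l}\bar b_{k,q}b_{k+1,\sigma},\qquad
Q_{k,q}=4a_{k,l}\bar b_{k,p}b_{k+1,\sigma},\qquad
Q_{k+1,\sigma}=4\bar a_{k,l}b_{k,p}b_{k,q},
\]
and $Q_{k,y}=0$ for the remaining labels. Solutions are global by conservation of mass.

Let $\rho=n^{-C_0}$, where $C_0$ is a large absolute constant. Define
\[
\beta_k=2^{-k/2}\rho,\qquad r_k^2=\frac1{2(\mu_k-1)},\qquad
\kappa_k=\frac4{\mu_k\sqrt{\mu_{k+1}}},\qquad
\tau_k=\frac{\log n}{\sqrt2\,\pi\kappa_0D\beta_k}.
\]
Then $\tau_k=2^{k/2}\tau_0$ and $\kappa_k=\kappa_0(1+O(m^{-1}))$.

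We write $O_*(X)$ for a quantity bounded by $n^CX$, where $C$ is independent of $n$, $t$, all indices, \emph{and $C_0$}. For example, $1\le\beta_k\tau_k=O_*(1)$. Only finitely many such exponents $C$ occur below. We take $C_0$ so large that each quantity $O_*(\rho)$ that occurs is at most $n^{-11}$.

Expand the unnormalized Fej\'er kernel as a sum of $m=D^2$ exponentials, with repetitions:
\[
F(\theta)=\Big|\sum_{r=1}^De^{ir\theta}\Big|^2=\sum_{l=1}^me^{-i\nu_l\theta},\qquad\nu_l\in\Z,\quad|\nu_l|<D.
\]
Note that $\nu_l/\tau_k=O_*(\beta_k)$. The initial data are
\begin{equation}\label{data}
\begin{gathered}
a_{k,l}(0)=-i\Big(1+\frac{\nu_l}{\tau_k}\Big)^{1/2}e^{6i\nu_l/5},\qquad c_{k,y}(0)=r_k,\\
b_{0,y}(0)=\rho\mu_0^{-1/2},\qquad b_{k,y}(0)=0\quad(k\ge1).
\end{gathered}
\end{equation}

Put $\|b_k\|^2=\sum_{y\in Y_k}|b_{k,y}|^2$. The first two terms of \eqref{eqb} do not change $\|b_k\|$. The terms $Q$ containing $a_{k,l}$ do not change $|b_{k,p}|^2+|b_{k,q}|^2+2|b_{k+1,\sigma}|^2$. Therefore $\sum_k2^k\|b_k\|^2=\rho^2$ for all time, and
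\begin{equation}\label{apriori}
\|b_k(t)\|\le\beta_k\qquad\text{for all }k\text{ and }t.
\end{equation}
Because of this bound, we will need to follow the $k$th generation only for times $O(\tau_k)$. Its later behavior plays no role.

\subsection{Control of the low modes}
Set
\[
a^0_{k,l}(t)=-ie^{-it}e^{-i\nu_l(t/\tau_k-6/5)},\qquad\text{so that}\qquad\sum_{l=1}^ma^0_{k,l}(t)=-ie^{-it}F\Big(\frac t{\tau_k}-\frac65\Big).
\]
Define $\chi_{k,y}$ by $c_{k,y}=r_ke^{ir_k^2t}\chi_{k,y}$.

\begin{lemma}\label{low}
For $0\le t\le100\tau_k$ we have $a_{k,l}=a^0_{k,l}+O_*(\beta_k)$. For $0\le t\le10\tau_k$ we have
\[
\chi_{k,y}=1+O_*(\beta_k),\qquad|\chi_{k,y}|^2=1+O_*(\beta_k^2),\qquad\dot\chi_{k,y}=O_*(\beta_k^2).
\]
\end{lemma}

\begin{proof}
Both time intervals have length $O_*(\beta_k^{-1})$. By \eqref{eqa} and \eqref{apriori}, $|a_{k,l}|$ has Lipschitz constant at most $4\beta_k^3$. Hence $|a_{k,l}|^2=1+\nu_l/\tau_k+O_*(\beta_k^2)$, and
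\[
i\dot a_{k,l}=(1+\nu_l/\tau_k)a_{k,l}+O_*(\beta_k^2).
\]
Integrating and using \eqref{data} proves the first claim.

In the derivative of $|b_{k,y}|^2+|c_{k,y}|^2$, the sums in \eqref{eqb} and \eqref{eqc} cancel. So, for $t\le10\tau_k$,
\[
\frac d{dt}\big(|b_{k,y}|^2+|c_{k,y}|^2\big)=2\operatorname{Im}(\bar b_{k,y}Q_{k,y})=O(\beta_k^3),
\]
where we used the first claim for $k-1$ and $k$. Together with \eqref{apriori}, this gives $|c_{k,y}|^2=r_k^2+O_*(\beta_k^2)$. Then \eqref{eqc} reads $i\dot c_{k,y}=-r_k^2c_{k,y}+O_*(\beta_k^2)$. Since $r_k^{-1}=O_*(1)$, the three estimates follow.
\end{proof}

\subsection{The averaged equation for the carriers}
Put $w_{k,y}=\bar\chi_{k,y}b_{k,y}$. By \eqref{eqb}, \eqref{apriori} and Lemma \ref{low},
\begin{equation}\label{eqw}
i\dot w_{k,y}=2r_k^2\sum_{y'\ne y}w_{k,y'}+Q_{k,y}(a^0,w)+O_*(\beta_k^3),\qquad0\le t\le5\tau_k.
\end{equation}
The linear operator on the right has eigenvalue $1$ on constant vectors, and eigenvalue $d_k=-1/(\mu_k-1)$ on vectors with sum zero. Accordingly, write
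\begin{equation}\label{split}
w_{k,y}=e^{-it}\beta_k\mu_k^{-1/2}z_k+e^{-id_kt}w^\perp_{k,y},\qquad\sum_yw^\perp_{k,y}=0.
\end{equation}
We have $z_0(0)=1$ and $z_k(0)=0$ for $k\ge1$. On $[0,5\tau_k]$, Lemma \ref{low}, \eqref{apriori} and \eqref{eqw} imply
\begin{equation}\label{slow}
|z_k|\le2,\qquad\dot z_k=O_*(\beta_k),\qquad w^\perp_{k,y}=O(\beta_k),\qquad\dot w^\perp_{k,y}=O_*(\beta_k^2).
\end{equation}
Finally, define
\[
\Gamma_k(t)=\sqrt2\,\kappa_k\beta_kF\Big(\frac t{\tau_k}-\frac65\Big)\ge0,\qquad0\le k<n.
\]
Terms containing $\Gamma_{-1}$ or $\Gamma_n$ are understood to be absent.

\begin{lemma}\label{average}
For $0\le k\le n$ and $0\le t\le\tau_{k+1}$,
\[
z_k(t)=z_k(0)+\int_0^t\big(\Gamma_{k-1}z_{k-1}^2-\Gamma_k\bar z_kz_{k+1}\big)\,dt'+O(n^{-11}).
\]
\end{lemma}

\begin{proof}
Summing \eqref{eqw} over $y$ gives
\[
i\dot z_k=\beta_k^{-1}\mu_k^{-1/2}e^{it}\sum_yQ_{k,y}(a^0,w)+O_*(\beta_k^2).
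\]
Insert \eqref{split} for the generations $k-1,k,k+1$. The bounds \eqref{slow} hold for all three on our interval. The terms with no factor $w^\perp$ add up to
\[
\kappa_{k-1}\frac{\beta_{k-1}^2}{\beta_k}z_{k-1}^2\,e^{-it}\sum_l\overline{a^0_{k-1,l}}
+2\kappa_k\beta_{k+1}\bar z_kz_{k+1}\,e^{it}\sum_la^0_{k,l}
=i\Gamma_{k-1}z_{k-1}^2-i\Gamma_k\bar z_kz_{k+1}.
\]
There are $O(m)$ other terms. Each has the form $e^{i\Omega t}f(t)$, with $f=O_*(\beta_k)$, $\dot f=O_*(\beta_k^2)$ and
\[
\Omega\in\{1-d_{k-1},\ 2-2d_{k-1},\ 1-d_{k+1},\ d_k-1,\ d_k-d_{k+1}\}.
\]
Here the slowly varying factors $e^{it}a^0$ are included in $f$. Since $\mu_k\ne\mu_{k+1}$, we always have $|\Omega|\gtrsim m^{-2}$. An integration by parts therefore bounds the integral of each such term by $O_*(\beta_k)$. The remainder $O_*(\beta_k^2)$ also integrates to $O_*(\beta_k)$. As $\beta_k\le\rho$, the lemma follows.
\end{proof}

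\subsection{The transfer of energy}
\begin{proof}[Proof of Proposition \ref{cascade}]
Let $W_k=[\tau_k,\tau_{k+1}]$ for $0\le k<n$. We have $\int_{-\pi}^\pi F=2\pi D$, and $F(\theta)\lesssim1$ for $1/5\le|\theta|\le\pi$. Under $t\mapsto t/\tau_k-6/5$, the interval $[0,\tau_{k+2}]$ becomes $[-6/5,4/5]$, and the image of $W_k$ contains $[-1/5,1/5]$. By the definition of $\tau_k$,
\begin{equation}\label{gate}
\int_{W_k}\Gamma_k=2\log n+O(n^{-11}),\qquad\int_{[0,\tau_{k+2}]\setminus W_k}\Gamma_k=O(n^{-11}).
\end{equation}
Lemma \ref{average} and \eqref{gate} give
\[
z_0(\tau_0)=1+O(n^{-11}),\qquad z_{k+1}(\tau_k)=O(n^{-11}).
\]
They also show that on $W_k$ the pair $(z_k,z_{k+1})$ satisfies the integral form of
\begin{equation}\label{SHG}
\dot Z_1=-\Gamma_k\bar Z_1Z_2,\qquad\dot Z_2=\Gamma_kZ_1^2
\end{equation}
with an error $O(n^{-11})$.

Let $\zeta=z_k(\tau_k)$ and $R_k=|\zeta|\le2$, and suppose that $R_k\ge1/2$. The system \eqref{SHG} is the classical one for second harmonic generation \cite{ABDP}. Its solution with value $(\zeta,0)$ at time $\tau_k$ is
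\[
Z_1=\frac{\zeta}{\cosh(R_kI)},\qquad Z_2=\frac{\zeta^2}{R_k}\tanh(R_kI),\qquad I(t)=\int_{\tau_k}^t\Gamma_k.
\]
On the set $|Z_1|,|Z_2|\le2$, the vector field in \eqref{SHG} has Lipschitz constant $4\Gamma_k$ in the maximum norm. By Gronwall's inequality and \eqref{gate},
\[
|z_k-Z_1|+|z_{k+1}-Z_2|\lesssim n^{-11}n^8=n^{-3}\qquad\text{on }W_k.
\]
At time $\tau_{k+1}$ we have $1-\tanh(R_kI)\le2e^{-I}\lesssim n^{-2}$. Hence $R_{k+1}\ge R_k-O(n^{-2})$. By induction, $R_k\ge1-O(n^{-1})$ for all $k\le n$, and in particular the assumption $R_k\ge1/2$ holds at each step.

Since $|Z_1|^2+|Z_2|^2=R_k^2$, we obtain $|z_k|^2+|z_{k+1}|^2\ge1-O(n^{-1})$ throughout $W_k$. By \eqref{split} and Lemma \ref{low}, it follows that $\|b_k\|^2+\|b_{k+1}\|^2\ge\beta_{k+1}^2/2$ there. Each amplitude occupies four lattice points, so
\[
\sum_{|j|\ge2^{k/2}}|v^n_j(t)|^2\ge2\beta_{k+1}^2=2^{-k}\rho^2,\qquad t\in W_k.
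\]
Set $T_n=\tau_0$. On $W_k$ we have $t/(2T_n)\le2^{k/2}\le t/T_n$, which gives \eqref{front} for $C_1$ large enough. The statements about $v^n(0)$ follow from \eqref{data} and Proposition \ref{set}.
\end{proof}

\section{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm1}(2)]
Let $n$ run through the powers of two with $n\ge n_0$, where $n_0$ is large. We first choose $\eta_n\in\Z^2$ with $|\eta_n|\le n^C$ so that the sets $\Lambda_n+\eta_n$ are disjoint and every right triangle in their union lies in just one of them.

Suppose the earlier translations have been chosen. Consider a triple $P_1,P_2,P_3$ containing points both of $\Lambda_n+\eta$ and of the earlier sets. Then $(P_1-P_2)\cdot(P_3-P_2)$ is a nonzero polynomial in $\eta$. Indeed, if both differences depend on $\eta$, its leading part is $|\eta|^2$. Otherwise one difference is a fixed nonzero vector, and the polynomial has a nonzero linear part. The squared distances between new and earlier points are also nonzero polynomials. There are $n^{O(1)}$ polynomials in all, so the Schwartz--Zippel lemma provides $\eta_n$.

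Now put
\[
\theta_n=\min\Big\{\log n,\ \inf_{t\ge2^{n/4}}\lambda(t)^{1/2}\Big\},\qquad\alpha_n=n^{-\theta_n},\qquad
v_j(t)=\sum_n\alpha_nv^n_{j-\eta_n}(\alpha_n^2t).
\]
Note that $\theta_n\to\infty$. Conservation of mass and $\#\Lambda_n\le n^C$ give $\|v^n(t)\|_{\ell^1}\le n^{O(1)}$ for all $t$. So the series converges in $\ell^1$, uniformly in time. By the choice of the translations, $v$ solves \eqref{red}. For every $s\ge0$,
\[
\|v(0)\|_{h^s}\lesssim_s\sum_{n\ge n_0}n^{C(s+1)-\theta_n}<\infty,
\]
and the right side tends to zero as $n_0\to\infty$. Let $u=e^{-2iMt}v$ with $M=\|v(0)\|_{\ell^2}^2$. By Theorem \ref{thm1}(1) and uniqueness in $\ell^1$, this is a global smooth solution of \eqref{RS}.

Given a large $t$, choose the power of two with $2\log_2t\le n<4\log_2t$, and set $t'=\alpha_n^2t$. Since $\theta_n\le\log n$, we have $t'=t^{1-o(1)}$. Thus $T_n\le t'\le2^{n/2}T_n$ and $|\eta_n|\le t'/(4T_n)$. From \eqref{front},
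\[
\|u(t)\|_{h^s}\ge\alpha_n\Big(\frac{t'}{4T_n}\Big)^sn^{-C_1}\frac{T_n}{t'}
\ge4^{-s}\,n^{-C_1s-(2s-1)\theta_n}\,t^{s-1}.
\]
Here $n\le(\log t)^2$ and $\theta_n\le\lambda(t)^{1/2}$. For fixed $s>1$ and large $t$, this implies \eqref{lower}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
By \eqref{asy}, $\|U(t)\|_{H^s}=\|G(\pi\log t)\|_{H^s}+o(1)$ for $0\le s\le K$. Also, $\|G(\tau)\|_{H^s}^2$ is comparable to
\begin{equation}\label{Gnorm}
\int_\R\Big(|\xi|^{2s}\|\widehat G(\tau,\xi,\cdot)\|_{\ell^2}^2+\|\widehat G(\tau,\xi,\cdot)\|_{h^s}^2\Big)\,d\xi.
\end{equation}
The first term of the integrand is conserved, and so is the second when $s=1$.

(1) Let $E(\xi)=\|\widehat G_0(\xi,\cdot)\|_{h^1}^2$. This function is integrable, and it is bounded by \eqref{Z}. For $2\le s\le K$, we apply \eqref{upper} for almost every $\xi$ and integrate. This gives $\|G(\tau)\|_{H^s}=O((\tau\sqrt{\log\tau})^{s-1})$. Interpolation with $H^1$ extends the bound to $1<s<2$. It remains to set $\tau=\pi\log t$.

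(2) Take $u$ from Theorem \ref{thm1}(2), applied with the function $\tau\mapsto\lambda(e^{\tau/\pi})^{1/2}$. Fix $\varphi\in C_c^\infty(\R)$ equal to $1$ on $[-1,1]$, and define $\widehat G_0(\xi,j)=\varphi(\xi)u_j(0)$. Then $\|G_0\|_{S^+}\lesssim\|u(0)\|_{h^K}$, which can be made arbitrarily small. Theorem \ref{thmHPTV} provides a solution $U$ satisfying \eqref{asy}.

For $|\xi|\le1$ we have $\widehat G(\tau,\xi,\cdot)=u(\tau)$. So \eqref{Gnorm} gives $\|G(\tau)\|_{H^s}\gtrsim\|u(\tau)\|_{h^s}$, and the lower bound follows from \eqref{lower}. Finally, $\limsup_{t\to\infty}\|U(t)\|_{H^1}\lesssim\|G_0\|_{H^1}$. Since $H^1(\R\times\T^2)$ embeds in $L^4$, the conserved mass and energy of $U$ are arbitrarily small.
\end{proof}

\section{Appendix: further remarks}\label{sec:app}

\begin{remark}
The function $\lambda$ is needed only to make the datum lie in every $h^s$. For a fixed $s>1$, one may take $\theta_n$ to be a large constant in Section 6. This gives a solution in $h^s$ with $\|u(t)\|_{h^s}\ge t^{s-1}(\log t)^{-C_s}$ for large $t$. For $s\ge2$, the upper and lower bounds then differ by a fixed power of $\log t$. We do not know the correct power.
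\end{remark}

\begin{remark}
The set $\Z^2\times\{0\}$ is closed in $\Z^d$. Hence the lower bound of Theorem \ref{thm1} holds for the cubic resonant system in every dimension $d\ge2$. We claim optimality only for $d=2$.
\end{remark}

\begin{remark}
For the full cubic NLS on $\T^2$, Theorem \ref{thm1} shows that the exponent $s-1$ in the known upper bounds cannot be lowered by an argument that also applies to the resonant system. Our construction does not prove that this exponent is attained by the full equation. It requires the time frequencies of the catalysts in the $k$th step to be accurate to within $o(\tau_k^{-1})$, and we do not control the nonresonant terms to that precision.
\end{remark}

\begin{thebibliography}{99}

\bibitem{ABDP} J.~A. Armstrong, N. Bloembergen, J. Ducuing and P.~S. Pershan, \emph{Interactions between light waves in a nonlinear dielectric}, Phys. Rev. 127 (1962), 1918--1939.

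\bibitem{BG} A. Biasi and P. G\'erard, \emph{Energy cascades and condensation via coherent dynamics in Hamiltonian systems}, arXiv:2412.03663.

\bibitem{B} J. Bourgain, \emph{Problems in Hamiltonian PDE's}, Geom. Funct. Anal., Special Volume (2000), Part I, 32--56.

\bibitem{CF} R. Carles and E. Faou, \emph{Energy cascades for NLS on the torus}, Discrete Contin. Dyn. Syst. 32 (2012), 2063--2077.

\bibitem{Chen} X. Chen, \emph{Infinite cascades for the defocusing cubic nonlinear Schr\"odinger equation on the square torus}, arXiv:2611.24906.

\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka and T. Tao, \emph{Transfer of energy to high frequencies in the cubic defocusing nonlinear Schr\"odinger equation}, Invent. Math. 181 (2010), 39--113.

\bibitem{GK} M. Guardia and V. Kaloshin, \emph{Growth of Sobolev norms in the cubic defocusing nonlinear Schr\"odinger equation}, J. Eur. Math. Soc. 17 (2015), 71--149; erratum, 19 (2017), 601--602.

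\bibitem{H} Z. Hani, \emph{Long-time instability and unbounded Sobolev orbits for some periodic nonlinear Schr\"odinger equations}, Arch. Ration. Mech. Anal. 211 (2014), 929--964.

\bibitem{HPTV} Z. Hani, B. Pausader, N. Tzvetkov and N. Visciglia, \emph{Modified scattering for the cubic Schr\"odinger equation on product spaces and applications}, Forum Math. Pi 3 (2015), e4; arXiv:1311.2275.

\bibitem{KP} N.~H. Katz and N. Pavlovi\'c, \emph{Finite time blow-up for a dyadic model of the Euler equations}, Trans. Amer. Math. Soc. 357 (2005), 695--708.

\bibitem{PTV} F. Planchon, N. Tzvetkov and N. Visciglia, \emph{On the growth of Sobolev norms for NLS on 2- and 3-dimensional manifolds}, Anal. PDE 10 (2017), 1123--1147.

\bibitem{T} T. Tao, \emph{Finite time blowup for an averaged three-dimensional Navier--Stokes equation}, J. Amer. Math. Soc. 29 (2016), 601--674.

\bibitem{YZ} K. Yang and Z. Zhao, \emph{On scattering asymptotics for the 2D cubic resonant system}, arXiv:2207.01185.

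\end{thebibliography}

\end{document}
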